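\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Perf}{\operatorname{Perf}}
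\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\xto}{\xrightarrow}

\begin{document}

\title{On the $K$-regularity of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

For a ring $R$, let $NK_n(R)$ be the cokernel of the split injection
$K_n(R) \to K_n(R[t])$. One calls $R$ $K_n$-regular if adjoining
finitely many variables never changes $K_n(R)$. This property implies
$K_{n-1}$-regularity~\cite[Corollary~2.1]{vorst}, and regular
noetherian rings have it in every degree~\cite{quillen}. Vorst's
conjecture is a converse in degree $\dim R + 1$. It was proved by
Corti\~{n}as, Haesemeyer, and Weibel~\cite{chw} in characteristic
zero, and by Geisser and Hesselholt~\cite{gh} over infinite perfect
fields that admit strong resolution of singularities. Kerz, Strunk,
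and Tamme~\cite{kst} removed the need for resolution. In mixed
characteristic, they treated excellent rings of dimension one with
perfect residue fields of odd characteristic.

It is a different problem to detect singularities in a degree that
does not depend on the dimension. A pair of crossing lines is
$K_1$-regular, so the least possible degree is $2$. For affine local
complete intersections of dimension $d$ over a field of characteristic
zero, Haesemeyer and Weibel~\cite{hw} lowered Vorst's bound to
$d/2+1$, and Shen~\cite{shen} then showed that degree $2$ suffices.
Degree $2$ also suffices for toric varieties~\cite{hhw}. The arguments
for complete intersections rest on mixed Hodge theory, and they leave
the problem open in positive and mixed characteristic. We solve it for
all complete intersections, with no assumption on the characteristic,
on the residue fields, or on excellence.

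\begin{bigthm}\label{main}
Let $R$ be a commutative noetherian ring whose local rings are complete
intersections. Suppose that $NK_i(R) = 0$ for one odd integer
$i \geqslant 1$ and that $NK_j(R) = 0$ for one even integer
$j \geqslant 2$. Then $R$ is regular. In particular, $R$ is
$K_2$-regular if and only if it is regular.
\end{bigthm}

The method also reaches the two degrees below $2$. We show in
Theorem~\ref{kone} that an isolated complete intersection singularity
is $K_1$-regular if and only if it is an ordinary double point of odd
dimension, and Theorem~\ref{kzero} determines the $K_0$-regular ones
in odd dimension. For complex hypersurfaces, these two results can
also be read off from Shen's criterion in terms of the minimal
exponent~\cite{shen}. As an application, we prove in
Theorem~\ref{tilting} that if a proper variety of odd dimension over a
perfect field has isolated complete intersection singularities and a
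tilting complex, then all its singular points are ordinary double
points. Kalck, Klapproth, and Pavic~\cite{kkp} obtained this
conclusion for complex varieties with ADE singularities, and they found
obstructions for further classes of hypersurface singularities. We do
not know whether $K_2$-regularity implies regularity for arbitrary
noetherian rings, but Theorem~\ref{deformation} covers a class of
singularities that need not be complete intersections.

The proof of Theorem~\ref{main} runs as follows. The idea, which is
that of Geisser and Hesselholt~\cite{gh}, is to build a symbol out of
units of the form $1+x$ and to show that it is non-zero by projecting
its Dennis trace to a summand of a relative Hochschild homology
group. Their symbols are products of $d+1$ units of the ring and so
have degree $d+1$. We use a single unit $1+t\theta$, where $\theta$ is
an endomorphism of degree $n$ of the residue field in the singularity
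category. Theorem~\ref{ktheorem} shows that, for an isolated
singularity with $NK_n(R) = 0$ and $n \geqslant 1$, every such $\theta$
has trace zero in Hochschild homology. Theorem~\ref{hhtheorem}
shows that, for a singular complete intersection of dimension $d$,
there is a $\theta$ with non-zero trace in each of the degrees
$1-d, 3-d, 5-d, \dots$. Either $i$ or $j$ belongs to this sequence,
whatever the value of $d$.

\section{$K$-theory}\label{ksection}

The goal of this section is Theorem~\ref{ktheorem}. Complexes and dg
algebras are graded homologically, and $K$ denotes non-connective
$K$-theory. The $K$-theory of a dg algebra $A$ is that of the category
$\Perf(A)$ of perfect right modules. A sequence
$\cP \to \cD \to \cS$ of pretriangulated dg categories is exact if
$\cP$ is a full subcategory of $\cD$ and $\cS$ agrees with the dg
quotient $\cD/\cP$ up to direct summands. Such a sequence stays exact
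when polynomial variables are adjoined~\cite{drinfeld}, and it induces
a long exact sequence of $K$-groups~\cite{schlichting}. Given variables
$\bt = (t_1,\dots,t_r)$, we write
$$\tK_n(X) = K_n(X[\bt])/K_n(X),$$
where $X$ is a ring, a scheme, a dg algebra, or a dg category. For
$r = 1$, this group is $NK_n(X)$.

Let $(R,\m,k)$ be a commutative noetherian local ring, and let
$D^b(R)$ be the bounded derived dg category of finitely generated
$R$-modules. The singularity category of $R$ is the dg quotient
$D^b(R)/\Perf(R)$, and we write $A(R)$ for the endomorphism dg algebra
of $k$ in this category. We call $R$ an \emph{isolated singularity} if
$R$ is not regular but $R_{\p}$ is regular for every prime
$\p \neq \m$. The next proposition is a variant of the standard
localization sequence for the singularity category;
compare~\cite{ps}.

\begin{prop}\label{shift}
Let $R$ be an isolated singularity with completion $\hat{R}$, and let
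$A = A(\hat{R})$. Then $\tK_n(R) \cong \tK_{n+1}(A)$ for every
$n \geqslant 0$ and any number of variables.
\end{prop}

\begin{proof}
Let $\cD \subset D^b(\hat{R})$ consist of the complexes with homology
of finite length, and let $\cP = \cD \cap \Perf(\hat{R})$. The
punctured spectrum of $R$ is regular, so its groups $\tK_*$
vanish. The localization theorem, together with excision for the flat
map $R[\bt] \to \hat{R}[\bt]$, therefore gives
$$\tK_n(R) \cong \tK_n(R \text{ on } \m) \cong
\tK_n(\hat{R} \text{ on } \m) \cong \tK_n(\cP);$$
see~\cite[Theorems~7.1 and~7.4]{tt}. The last isomorphism holds because
the Koszul complex on generators of $\m$ generates the perfect
$\hat{R}[\bt]$-complexes supported over $\m$.

Let $\varphi \colon P \to M$ be a map from a perfect
$\hat{R}$-complex to an object of $\cD$, and let $x \in \m$. Some
power $x^N$ annihilates $\varphi$, so $\varphi$ factors through the
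cone of $x^N \colon P \to P$. Repeating this for a set of generators of
$\m$, we factor $\varphi$ through an object of $\cP$. Hence $\cD/\cP$
embeds fully faithfully in the singularity category. Since $k$
generates $\cD$, we obtain an exact sequence
$$\cP \to \cD \to \Perf(A).$$

It remains to see that $\tK_n(\cD) = 0$ for $n \geqslant 0$. By flat
base change, $\cD[\bt]$ embeds fully faithfully in
$D^b(\hat{R}[\bt])$. As $k[\bt]$ is regular, the thick subcategory
generated by its image consists of all complexes whose homology is
annihilated by a power of $\m$. The theorem of the
heart~\cite{barwick} and d\'{e}vissage~\cite{quillen} now identify
$K_n(\cD[\bt])$ with $K_n(k[\bt]) = K_n(k)$ for $n \geqslant 0$.
\end{proof}

For a dg algebra $A$ over a commutative ring $Q$, we write $\HH(A/Q)$
for the Hochschild complex of a model of $A$ that is cofibrant over
$Q$. The inclusion of the $0$-simplices induces a map
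$$\tr \colon H_n(A) \to \HH_n(A/Q).$$

\begin{theorem}\label{ktheorem}
Let $R$ be an isolated singularity, let $A = A(\hat{R})$, and let
$Q \to \hat{R}$ be a map of commutative rings. Let $n \geqslant 0$ and
$\theta \in H_n(A)$, and if $n = 0$, assume that $\theta$ is
nilpotent. If $NK_n(R) = 0$, then $\tr(\theta) = 0$ in $\HH_n(A/Q)$.
\end{theorem}

\begin{proof}
We grade $\HH(A[t]/Q)$ by giving $t$ weight one. By the K\"{u}nneth
formula, the summand of weight one of $\HH_{n+1}(A[t]/Q)$ is
$$\HH_{n+1}(A/Q) \cdot t \;\oplus\; \HH_n(A/Q) \cdot dt.$$
Represent $\theta$ by a cycle. The normalized Hochschild cycle
$1 \otimes t\theta$ is the image of $t\theta$ under Connes' operator,
which is a derivation for the K\"{u}nneth product on
homology~\cite[Section~4.3]{loday}. Its second component is therefore
$\pm\tr(\theta) \cdot dt$. We claim that there is a symbol
$$\{1+t\theta\} \in K_{n+1}(A[t])$$
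whose Dennis trace has weight one component $\pm 1 \otimes t\theta$.
The theorem follows from this claim. Indeed, if $NK_n(R) = 0$, then
Proposition~\ref{shift} shows that the symbol comes from $K_{n+1}(A)$,
so its trace has weight zero.

If $n = 0$, then $1+t\theta$ is a unit of $H_0(A)[t]$, and we take its
class in $K_1(A[t])$. Reduction modulo $t^2$ does not change the
summand of weight one. After this reduction, the symbol is the image of
$\{1+y\}$ under the map $\Z[y]/(y^2) \to A[t]/(t^2)$ that sends $y$ to
$t\theta$. The Dennis trace of $\{1+y\}$ is
$1 \otimes y - y \otimes y$, as in~\cite[Section~2]{gh}, and the second
term maps to weight two.

If $n \geqslant 1$, let $G = \Omega S^{n+1}$. The chain algebra of $G$
is quasi-isomorphic to the free algebra $\Z\langle y \rangle$ on a
cycle of degree $n$. The map
$S^{n+1} = BG \to BGL_1(\Z\langle y \rangle)$ defines a class
$$\{1+y\} \in K_{n+1}(\Z\langle y \rangle).$$
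The Hochschild homology of $\Z\langle y \rangle$ is the homology of the
free loop space of $BG$, and on $BG$ the Dennis trace is induced by the
inclusion of the constant loops~\cite[Sections~7.3
and~8.4]{loday}. Evaluation of loops thus takes the trace of $\{1+y\}$
to a generator of
$$H_{n+1}(S^{n+1}) = \Tor_{n+1}^{\Z\langle y \rangle}(\Z,\Z).$$
In degree $n+1$, the normalized Hochschild complex of
$\Z\langle y \rangle$ is spanned by $1 \otimes y$ and, if $n = 1$, by
$y^2$. The first of these maps to a generator of the $\Tor$-group and
the second to zero. Hence the trace of $\{1+y\}$ is
$\pm 1 \otimes y$, up to a multiple of $y^2$ when $n = 1$. We define
$\{1+t\theta\}$ as the image of $\{1+y\}$ under the map
$\Z\langle y \rangle \to A[t]$ that sends $y$ to $t\theta$. Since $y^2$
maps to weight two, this proves the claim.
\end{proof}

\section{Hochschild homology}\label{hhsection}

We now produce endomorphisms with non-zero trace. Here the singularity
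need not be isolated.

\begin{theorem}\label{hhtheorem}
Let $(Q,\n,k)$ be a commutative noetherian local ring, let
$f \in \n^2$ be a non-zero-divisor, and let $R = Q/(f)$. Put
$A = A(R)$ and $g = \depth R$. Then the map
$$\tr \colon H_{2s-g+1}(A) \to \HH_{2s-g+1}(A/Q)$$
is non-zero for every integer $s \geqslant 0$.
\end{theorem}

We keep this notation throughout the section and begin by describing
$H_*(A)$. For $X \in D^b(R)$, let $X^{\vee} = \RHom_R(X,R)$. By the
construction of the dg quotient~\cite{drinfeld}, the complex of maps
from $X$ to $Y$ in the singularity category is the cone of the
composition map $Y \Lotimes_R X^{\vee} \to \RHom_R(X,Y)$. With
$T = k \Lotimes_R k^{\vee}$, we thus have an exact triangle
\begin{equation}\label{triangle}
T \to \RHom_R(k,k) \to A \xto{\partial} T[1].
\end{equation}
The algebra $E = \Ext_R^*(k,k)$, placed in degrees $\leqslant 0$, acts
on the resulting long exact sequence through the variable $Y$.

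The dg algebra $R^e = R \Lotimes_Q R$ has homology $R$ in degrees $0$
and $1$ and no other homology. Its Postnikov decomposition is an exact
triangle of $R^e$-modules
$$R[1] \to R^e \to R \xto{\chi} R[2].$$
Applying $Y \Lotimes_R -$, we get a triangle
\begin{equation}\label{operator}
Y[1] \to Y \Lotimes_Q R \to Y \xto{\chi} Y[2]
\end{equation}
that is natural in $Y$. Up to sign, $\chi$ is the usual cohomology
operator attached to $f$; see~\cite{as}. Taking $Y = k$, we obtain an
element of $\Ext_R^2(k,k)$, which we also call $\chi$. Since it comes
from a natural transformation that commutes with shifts, its image in
$H_*(A)$ is central.

\begin{lemma}\label{divisible}
Multiplication by $\chi$ on $H_*(T)$ is surjective and locally
nilpotent, and the triangle~\eqref{triangle} induces a short exact
sequence
$$0 \to E \to H_*(A) \xto{\partial} H_{*-1}(T) \to 0.$$
\end{lemma}

\begin{proof}
The triangle~\eqref{operator} gives exact sequences
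$$\Tor_n^Q(k,k) \to \Tor_n^R(k,k) \xto{\chi} \Tor_{n-2}^R(k,k).$$
Because $f \in \n^2$, the Poincar\'{e} series of $k$ satisfy
$P_k^R(z) = P_k^Q(z)/(1-z^2)$; see~\cite[Proposition~3.3.5]{avramov}.
So the dimension of the middle term is the sum of the dimensions of the
outer terms, and $\chi$ is surjective on $\Tor_*^R(k,k)$. It is locally
nilpotent there, since it lowers degrees. Computing $k^{\vee}$ by an
injective resolution of $R$ gives a complex of $k$-vector spaces. Hence
$k^{\vee}$ is a direct sum of shifts of $k$, and $H_*(T)$ is a direct
sum of shifts of the $E$-module $\Tor_*^R(k,k)$. This proves the first
statement. It follows that every element in the image of
$H_*(T) \to E$ is divisible by all powers of $\chi$. As $E$ vanishes in
positive degrees, this image is zero.
\end{proof}

The homology of $T$ is annihilated by the maximal ideal $\m$ of $R$, so
the evaluation map $T \to R$ induces a map to local cohomology
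$$\ev \colon H_{-g}(T) \to H_{\m}^g(R).$$
Its composite with the map
$\Ext_R^g(k,R) = H_{-g}(k^{\vee}) \to H_{-g}(T)$ induced by $R \to k$ is
the canonical map $\Ext_R^g(k,R) \to H_{\m}^g(R)$. Since $g$ is the
depth, the latter is the inclusion of the socle, which is
non-zero. Thus $\ev \neq 0$. For $s \geqslant 0$, we define
\begin{equation}\label{tau}
\tau_s \colon H_{2s-g+1}(A) \to H_{\m}^g(R), \qquad
\tau_s(\theta) = \ev(\chi^s \partial\theta).
\end{equation}

\begin{lemma}\label{factor}
The map $\tau_s$ factors through
$\tr \colon H_{2s-g+1}(A) \to \HH_{2s-g+1}(A/Q)$.
\end{lemma}

\begin{proof}
Let $\cC$ be a model, cofibrant over $Q$, of the full dg subcategory of
$D^b(R)$ with objects $R$ and $k$. Let $\cC'$ be its dg quotient by the
object $R$, so that $\cC'$ is Morita equivalent to $A$. The
triangle~\eqref{triangle} is the value at $(k,k)$ of an exact triangle
of $\cC$-bimodules
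$$F \to \cC \to \cC' \to F[1], \qquad
F(X,Y) = \cC(R,Y) \Lotimes_R \cC(X,R).$$
We take Hochschild homology of $\cC$ over $Q$ with coefficients in
these bimodules. Since $\cC' \Lotimes_{\cC} \cC' \simeq \cC'$, we have
$$\HH(\cC/Q;\cC') \simeq \HH(\cC'/Q) \simeq \HH(A/Q).$$
Interchanging the two tensor products, and using that
$\cC(-,R) \Lotimes_{\cC} \cC(R,-) \simeq R$, we also have
$$\HH(\cC/Q;F) \simeq R \Lotimes_{R^e} R.$$
Under this equivalence, the inclusion of $0$-simplices
$F(k,k) \to \HH(\cC/Q;F)$ becomes the map
$$\gamma \colon T \simeq R \Lotimes_{R^e} (k^{\vee} \Lotimes_Q k)
\to R \Lotimes_{R^e} R$$
induced by the composition map $k^{\vee} \Lotimes_Q k \to R$. The
inclusion of $0$-simplices is natural in the bimodule, so we get a
commutative square in the derived category of $Q$:
$$\xymatrix{
A \ar[r]^-{\partial} \ar[d]_{\tr} & T[1] \ar[d]^{\gamma} \\
\HH(A/Q) \ar[r]^-{\delta} & (R \Lotimes_{R^e} R)[1].
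}$$

The bimodule map $\chi \colon R \to R[2]$ acts on the functor
$R \Lotimes_{R^e} -$ through the left-hand factor, and therefore
commutes with $\gamma$. On
$T \simeq k \Lotimes_R R \Lotimes_R k^{\vee}$, this is the action of
$\chi$ considered above. Let $\mu \colon R \Lotimes_{R^e} R \to R$ be
the multiplication. Then $\mu\gamma$ is the evaluation map $T \to R$,
and the square gives
$$(\mu \chi^s \delta) \circ \tr = (\mu\gamma) \circ \chi^s \circ \partial
\colon A \to R[2s+1].$$
The homology of $A$ and of $T$ is $\n$-power torsion. So is that of
$\HH(A/Q)$, which is built from tensor powers of $A$. The local
cohomology functor $\mathbf{R}\Gamma_{\n}$ therefore leaves these three
complexes unchanged. Applying it to the last equation and taking
homology in degree $2s-g+1$, we obtain the required factorization.
\end{proof}

\begin{remark}
The injectivity of $E \to H_*(A)$ holds for every singular local ring,
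by a theorem of Martsinkovsky; see~\cite{av}. For Gorenstein rings, the
map $\tau_0$ is an instance of Amiot's construction~\cite{amiot} of a
trace form on a quotient category. The description of that
construction by a connecting map in Hochschild homology appears, over
a field, in the work of Keller and Liu~\cite{kl}. Working over $Q$
allows us to combine it with $\chi$, and it is this that moves the
trace from degree $1-g$ into positive degrees.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{hhtheorem}]
The maps $\partial$ and $\chi^s$ in~\eqref{tau} are surjective by
Lemma~\ref{divisible}, and $\ev$ is non-zero. Hence $\tau_s \neq 0$,
and Lemma~\ref{factor} shows that $\tr \neq 0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We first combine the two preceding sections to prove
Theorem~\ref{main}, and then turn to the degrees $0$ and $1$.

\begin{theorem}\label{deformation}
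Let $R$ be an isolated singularity such that $\hat{R} = Q/(f)$, where
$(Q,\n)$ is a commutative noetherian local ring and $f \in \n^2$ is a
non-zero-divisor. Then $NK_n(R) \neq 0$ for every $n \geqslant 1$ such
that $n + \depth R$ is odd. In particular, $R$ is not $K_2$-regular.
\end{theorem}

\begin{proof}
Let $g = \depth R = \depth \hat{R}$, and write $n = 2s-g+1$ with
$s \geqslant 0$. By Theorem~\ref{hhtheorem}, some
$\theta \in H_n(A(\hat{R}))$ has non-zero trace over $Q$. So
$NK_n(R) \neq 0$ by Theorem~\ref{ktheorem}. This applies to $n = 1$ or
to $n = 2$, and $K_2$-regularity implies $K_1$-regularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $R$ is not regular, and let $\p$ be minimal among the
primes at which it is not regular. Then $R_{\p}$ is an isolated
singularity. By Vorst's localization theorem, $NK_n(R[1/a])$ is a
colimit of copies of $NK_n(R)$ for every $a \in R$; see~\cite{vorst}
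and~\cite[Section~V.8]{weibel}. Passing to the colimit over
$a \notin \p$, we find that $NK_i(R_{\p})$ and $NK_j(R_{\p})$ vanish.

The completion of $R_{\p}$ has a minimal Cohen presentation
$S/(f_1,\dots,f_c)$. Here $S$ is a regular local ring, and
$f_1,\dots,f_c$ is a regular sequence in the square of its maximal
ideal. We have $c \geqslant 1$, because $R_{\p}$ is not regular. So
Theorem~\ref{deformation} applies with $Q = S/(f_2,\dots,f_c)$ and
$f = f_1$. One of $i + \depth R_{\p}$ and $j + \depth R_{\p}$ is odd,
and this is a contradiction. The last statement of the theorem follows
by taking $i = 1$ and $j = 2$.
\end{proof}

From here on, $(R,\m,k)$ is an isolated singularity of dimension $d$
that is a complete intersection. We write
$\hat{R} = S/(f_1,\dots,f_c)$ and choose $Q$ and $f$ as in the proof
above, and we use the notation of Section~\ref{hhsection} for
$\hat{R}$. This ring is Gorenstein, so $g = d$ and
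\begin{equation}\label{gorenstein}
H_n(T) \cong \Tor_{n+d}^{\hat{R}}(k,k).
\end{equation}
The quadratic parts of $f_1,\dots,f_c$ are quadratic forms
$q_1,\dots,q_c$, possibly zero, on the tangent space
$V = \Ext_{\hat{R}}^1(k,k)$, which has dimension $d+c$. We recall
Sj\"{o}din's description of $E$; see~\cite{sjodin}
and~\cite[Section~10.2]{avramov}. The $k$-algebra $E$ is generated by
$V$ and the central cohomology operators
$\chi = \chi_1, \chi_2, \dots,\chi_c$. For a suitable choice of signs of
these operators, the relations are
$$v^2 = q_1(v)\chi_1 + \dots + q_c(v)\chi_c \qquad (v \in V).$$
Moreover, $E$ is a free module over the polynomial ring
$k[\chi_1,\dots,\chi_c]$. A basis is given by the ordered square-free
monomials $v_I$ in a basis of $V$.

Suppose that $c = 1$. Then $Q = S$ is regular, so
$k \Lotimes_Q \hat{R}$ is perfect, and~\eqref{operator} shows that
$\chi$ is a unit of $H_*(A)$. By Lemma~\ref{divisible}, we conclude
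that $H_*(A) = E[\chi^{-1}]$. Writing $C = C_0 \oplus C_1$ for the
Clifford algebra of $q = q_1$, we obtain isomorphisms
\begin{equation}\label{clifford}
H_0(A) \cong C_0, \qquad H_1(A) \cong C_1
\end{equation}
of rings and of $C_0$-bimodules, respectively. If $d$ is odd, we call
$R$ an \emph{ordinary double point} when $c = 1$ and the polar bilinear
form of $q$ is non-degenerate.

The proof of the next lemma follows the localization argument of
Blumberg and Mandell~\cite{bm} for topological $K$-theory.

\begin{lemma}\label{semisimple}
Suppose that $d$ is odd, that $c = 1$, and that $C_0$ is semisimple.
Then, for any number of variables,
$$\tK_0(R) = 0, \qquad
\tK_1(R) \cong (C_1/[C_0,C_1]) \otimes_{\Z} (\Z[\bt]/\Z).$$
\end{lemma}

\begin{proof}
As $\dim V \geqslant 2$ and $C_0$ is semisimple, the form $q$ is not
zero. A vector $v$ with $q(v) \neq 0$ is a unit of $H_*(A)$, and its
inverse $u$ has degree $1$. Let $B$ be the connective cover of $A$. The
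cone of $u \colon B[1] \to B$ is $H_0(B) = C_0$. Hence $C_0$ is a
perfect $B$-module and $\RHom_B(C_0,A) = 0$. The cone of $B \to A$ is
the colimit of its bounded truncations, so it lies in the localizing
subcategory generated by $C_0$. Therefore $A$ is the localization of
$B$ away from $C_0$, and there is an exact sequence
$$\cD' \to \Perf(B) \to \Perf(A),$$
where $\cD'$ is the thick subcategory generated by $C_0$.

The ring $C_0[\bt]$ is regular noetherian. So the thick subcategory of
$\Perf(B[\bt])$ that it generates consists of the dg modules whose
total homology is finitely generated over $C_0[\bt]$. By the theorem of
the heart~\cite{barwick}, we get
$K_n(\cD'[\bt]) \cong K_n(C_0[\bt]) \cong K_n(C_0)$ for
$n \geqslant 0$. Together with Proposition~\ref{shift}, this gives
$$\tK_n(R) \cong \tK_{n+1}(A) \cong \tK_{n+1}(B) \qquad (n \geqslant 0).$$
By Waldhausen's computation of the first relative
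$K$-group~\cite[Propositions~1.1 and~1.2]{waldhausen}, the fiber of
$K(B[\bt]) \to K(C_0[\bt])$ is $1$-connected with second homotopy group
$$\HH_0(C_0[\bt];H_1(B)[\bt]) = (C_1/[C_0,C_1])[\bt].$$
Since $\tK_*(C_0) = 0$, the lemma follows.
\end{proof}

\begin{theorem}\label{kzero}
Let $R$ be an isolated complete intersection singularity of odd
dimension. The following are equivalent.
\begin{enumerate}
\item[(1)] The ring $R$ is $K_0$-regular.
\item[(2)] The group $NK_0(R)$ is zero.
\item[(3)] We have $c = 1$, and the even Clifford algebra $C_0$ is
semisimple.
\end{enumerate}
If the residue field is perfect or has characteristic different from
$2$, then these conditions hold if and only if $R$ is an ordinary
double point.
\end{theorem}

\begin{proof}
Clearly (1) implies (2), and (3) implies (1) by
Lemma~\ref{semisimple}. Assume (2), and let $s = (d-1)/2$. By
Theorem~\ref{ktheorem} and Lemma~\ref{factor}, the map
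$\tau_s \colon H_0(A) \to H_{\m}^d(\hat{R})$ vanishes on all nilpotent
elements.

Suppose that $c \geqslant 2$. We use the splitting of $H_*(A)$ found by
Avramov and Veliche~\cite{av}, and include the argument. Let
$\mathfrak{a} = (\chi_1,\dots,\chi_c)$, and let $J \subset H_*(A)$ be
the $\mathfrak{a}$-power torsion submodule. The module $E$ is free over
$k[\chi_1,\dots,\chi_c]$, so $H_{\mathfrak{a}}^0(E)$ and
$H_{\mathfrak{a}}^1(E)$ vanish. The module $H_*(T)$ is
$\mathfrak{a}$-power torsion by~\eqref{gorenstein}. Hence $\partial$
maps $J$ isomorphically onto $H_{*-1}(T)$, and $\chi$ acts surjectively
on $J$. Given $x,y \in J$, choose $N$ with $\chi^Nx = 0$ and write
$y = \chi^Ny'$. Since $\chi$ is central, $xy = \chi^Nxy' = 0$. Now
$\tau_s$ is non-zero and factors through $\partial$, so it is non-zero
on some element of $J$ of degree zero. This element has square zero,
which is a contradiction.

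Thus $c = 1$, and $H_0(A) = C_0$ has a basis consisting of the
monomials $v_I$ with $I \subset \{1,\dots,d+1\}$ of even
cardinality. By~\eqref{gorenstein}, the module $H_{-d}(T)$ has length
one, so $\ev$ is injective. Therefore $\tau_s(\theta) = 0$ if and only
if $\chi^s\theta$ lies in $E$. As $2s = d-1$, the kernel of $\tau_s$ is
spanned by the $v_I$ with $|I| \leqslant d-1$. In other words,
$\tau_s$ detects the coefficient of $v_1 \cdots v_{d+1}$.

Let $x \in C_0$ be non-zero. Choose $I$ of maximal cardinality such
that $v_I$ occurs in $x$, and let $I'$ be its complement. The
coefficient of $v_1 \cdots v_{d+1}$ in $xv_{I'}$ is, up to sign, the
coefficient of $v_I$ in $x$. So $\tau_s(xv_{I'}) \neq 0$, and $xv_{I'}$
is not nilpotent. Hence $x$ is not in the radical of $C_0$, which
proves (3).

For the last statement, recall that $C_0$ is separable if the polar
form is non-degenerate~\cite[Chapter~IV]{knus}. Suppose that it is
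degenerate. Then its radical contains a vector $v \neq 0$ with
$q(v) = 0$. This is clear in characteristic different from $2$. In
characteristic $2$, the radical has even dimension, and if $k$ is
perfect, then the restriction of $q$ to the radical is the square of a
linear form. For such a vector $v$, the ideal $vC_1$ of $C_0$ is
non-zero and has square zero, so $C_0$ is not semisimple.
\end{proof}

In degree one, no assumption on the residue field is needed.

\begin{theorem}\label{kone}
An isolated complete intersection singularity is $K_1$-regular if and
only if it is an ordinary double point of odd dimension.
\end{theorem}

\begin{proof}
Let $R$ be an ordinary double point of odd dimension. Then $C_0$ is
separable, and its center $Z$ is a quadratic \'{e}tale $k$-algebra
whose non-trivial automorphism satisfies $xz = \bar{z}x$ for
$x \in C_1$ and $z \in Z$; see~\cite[Chapter~IV]{knus}. Choose $z$ such
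that $z - \bar{z}$ is a unit. From $zx - xz = (z-\bar{z})x$ we get
$C_1 = [C_0,C_1]$, so $R$ is $K_1$-regular by Lemma~\ref{semisimple}.

Conversely, let $R$ be $K_1$-regular. Then $d$ is odd by
Theorem~\ref{deformation}. Since $R$ is also $K_0$-regular,
Theorem~\ref{kzero} shows that $c = 1$ and that $C_0$ is
semisimple. Suppose that $v \neq 0$ lies in the radical of the polar
form. Then $q(v) \neq 0$, since otherwise $vC_1$ would be a non-zero
nilpotent ideal of $C_0$. So $v$ is a unit that commutes with $C_0$,
and
$$C_1/[C_0,C_1] \cong C_0/[C_0,C_0].$$
The reduced trace shows that this group is non-zero, and then
$NK_1(R) \neq 0$ by Lemma~\ref{semisimple}. Hence the polar form is
non-degenerate.
\end{proof}

\begin{theorem}\label{tilting}
Let $X$ be a proper variety of odd dimension over a perfect field, with
finitely many singular points. Suppose that $\Perf(X)$ is generated, as
a thick subcategory, by a complex $G$ with $\Hom(G,G[i]) = 0$ for all
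$i > 0$. Then every singular point at which $X$ is a local complete
intersection is an ordinary double point.
\end{theorem}

\begin{proof}
The dg algebra $\Gamma = \RHom(G,G)$ is connective, the algebra
$H_0(\Gamma)$ is finite dimensional, and
$\Perf(X) \simeq \Perf(\Gamma)$. Let $\bar{\Gamma}$ be the quotient of
$H_0(\Gamma)$ by its radical. Then
$$K_0(X[t]) \cong K_0(\Gamma[t]) \cong K_0(H_0(\Gamma)[t]) \cong
K_0(\bar{\Gamma}[t]) \cong K_0(\bar{\Gamma}),$$
and hence $NK_0(X) = 0$. The complement of the singular points is
regular, so localization and excision~\cite[Theorems~7.1 and~7.4]{tt}
give
$$NK_0(X) \cong \bigoplus_x NK_0(\mathcal{O}_{X,x}),$$
where $x$ ranges over the singular points. Each $\mathcal{O}_{X,x}$ is
an isolated singularity of odd dimension with perfect residue field, so
the statement follows from Theorem~\ref{kzero}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{amiot}
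C.~Amiot, \emph{Cluster categories for algebras of global dimension $2$
and quivers with potential}, Ann. Inst. Fourier \textbf{59} (2009),
2525--2590.

\bibitem{avramov}
L.~L. Avramov, \emph{Infinite free resolutions}, Six lectures on
commutative algebra, Progr. Math., vol.~166, Birkh\"{a}user, Basel,
1998, pp.~1--118.

\bibitem{as}
L.~L. Avramov and L.-C. Sun, \emph{Cohomology operators defined by a
deformation}, J. Algebra \textbf{204} (1998), 684--710.

\bibitem{av}
L.~L. Avramov and O.~Veliche, \emph{Stable cohomology over local
rings}, Adv. Math. \textbf{213} (2007), 93--139.

\bibitem{barwick}
C.~Barwick, \emph{On exact $\infty$-categories and the theorem of the
heart}, Compos. Math. \textbf{151} (2015), 2160--2186.

\bibitem{bm}
A.~J. Blumberg and M.~A. Mandell, \emph{The localization sequence for
the algebraic $K$-theory of topological $K$-theory}, Acta Math.
\textbf{200} (2008), 155--179.

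\bibitem{chw}
G.~Corti\~{n}as, C.~Haesemeyer, and C.~A. Weibel, \emph{$K$-regularity,
$\operatorname{cdh}$-fibrant Hochschild homology, and a conjecture of
Vorst}, J. Amer. Math. Soc. \textbf{21} (2008), 547--561.

\bibitem{drinfeld}
V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra
\textbf{272} (2004), 643--691.

\bibitem{gh}
T.~Geisser and L.~Hesselholt, \emph{On a conjecture of Vorst}, Math. Z.
\textbf{270} (2012), 445--452.

\bibitem{hhw}
C.~Haesemeyer and G.~Henderson-Walshe, \emph{$K_2$-regularity is
equivalent to smoothness for toric varieties}, arXiv:2608.27761.

\bibitem{hw}
C.~Haesemeyer and C.~A. Weibel, \emph{$K_2$-regularity and normality},
arXiv:2501.01567.

\bibitem{kkp}
M.~Kalck, C.~Klapproth, and N.~Pavic, \emph{Obstructions to
semiorthogonal decompositions for singular projective varieties II:
Representation theory}, preprint, 2024.

\bibitem{kl}
B.~Keller and J.~Liu, \emph{On Amiot's conjecture}, preprint, 2023.

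\bibitem{kst}
M.~Kerz, F.~Strunk, and G.~Tamme, \emph{Towards Vorst's conjecture in
positive characteristic}, Compos. Math. \textbf{157} (2021),
1143--1171.

\bibitem{knus}
M.-A. Knus, \emph{Quadratic and Hermitian forms over rings},
Grundlehren Math. Wiss., vol.~294, Springer-Verlag, Berlin, 1991.

\bibitem{loday}
J.-L. Loday, \emph{Cyclic homology}, second ed., Grundlehren Math.
Wiss., vol.~301, Springer-Verlag, Berlin, 1998.

\bibitem{ps}
N.~Pavic and E.~Shinder, \emph{$K$-theory and the singularity category
of quotient singularities}, Ann. K-Theory \textbf{6} (2021), 381--424.

\bibitem{quillen}
D.~Quillen, \emph{Higher algebraic $K$-theory I}, Algebraic $K$-theory
I, Lecture Notes in Math., vol.~341, Springer-Verlag, Berlin, 1973,
pp.~85--147.

\bibitem{schlichting}
M.~Schlichting, \emph{Negative $K$-theory of derived categories}, Math.
Z. \textbf{253} (2006), 97--134.

\bibitem{shen}
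W.~Shen, \emph{On higher Du Bois singularities and $K$-regularity},
arXiv:2504.12402.

\bibitem{sjodin}
G.~Sj\"{o}din, \emph{A set of generators for $\Ext_R(k,k)$}, Math.
Scand. \textbf{38} (1976), 199--210.

\bibitem{tt}
R.~W. Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of
schemes and of derived categories}, The Grothendieck Festschrift III,
Progr. Math., vol.~88, Birkh\"{a}user, Boston, 1990, pp.~247--435.

\bibitem{vorst}
T.~Vorst, \emph{Localization of the $K$-theory of polynomial
extensions}, Math. Ann. \textbf{244} (1979), 33--53.

\bibitem{waldhausen}
F.~Waldhausen, \emph{Algebraic $K$-theory of topological spaces I},
Algebraic and geometric topology, Proc. Sympos. Pure Math., vol.~32,
part~1, Amer. Math. Soc., Providence, RI, 1978, pp.~35--60.

\bibitem{weibel}
C.~A. Weibel, \emph{The $K$-book}, Grad. Stud. Math., vol.~145, Amer.
Math. Soc., Providence, RI, 2013.

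\end{thebibliography}

\end{document}
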